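\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\St}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\def\d{\partial}
\def\un{{1\!\! 1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[On Whitham averaging]{On Whitham averaging of the Dubrovin--Zhang hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Whitham averaging leads from one Dubrovin--Zhang hierarchy to another. Given a semi-simple cohomological field theory of rank $s$ and numbers of phases $g_1,\dots,g_s$, we construct a semi-simple Frobenius manifold of dimension $s+2\sum g_\alpha$. Its principal hierarchy contains the multi-phase Whitham equations of the Dubrovin--Zhang hierarchy of the theory, and its flat metric is the average of the Dubrovin--Zhang bracket. The Fourier series of its total descendant potential is a tau-function of the original hierarchy, to all orders in the modulation parameter.

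In the conformal case the new Frobenius manifold is analytic and conformal, and its intersection form is the average of the second bracket. Its symmetrized Stokes matrix is obtained from the original one by repeating the $\alpha$-th row and column $2g_\alpha+1$ times.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In~\cite{DZ}, Dubrovin and Zhang attached a hierarchy of dispersive PDEs to every conformal semi-simple Frobenius manifold. Buryak, Posthuma and Shadrin~\cite{BPS1,BPS2} extended the construction to all semi-simple cohomological field theories (CohFTs). They proved that the equations and the Poisson bracket are polynomial by following them along the orbit of the Givental group through several copies of KdV. The second bracket was shown to be polynomial in~\cite{LWZ}.

An older construction goes in the opposite direction, from a dispersive hierarchy to Frobenius manifolds. Slow modulations of the $g$-phase solutions of KdV obey the Whitham equations, a system of hydrodynamic type with $2g+1$ Riemann invariants~\cite{Wh,FFM}. Dubrovin and Novikov showed how such a system inherits a Poisson bracket~\cite{DN}. Dubrovin~\cite{Du1,Du2}, using Krichever's description of averaging~\cite{Kr}, found that for hierarchies of Gelfand--Dickey type the Whitham equations belong to the principal hierarchy of a Frobenius structure on a Hurwitz space; see~\cite{Ro} for further examples. These results start from a Lax operator and its spectral curves. The definition of a general Dubrovin--Zhang hierarchy, for instance the one for the Gromov--Witten theory of $\mathbb P^2$, provides neither.

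Here we develop Whitham theory for all semi-simple CohFTs. Let $M$ be the underlying Frobenius manifold, let $s=\dim M$, and fix $g=(g_1,\dots,g_s)\in\Z_{\ge0}^s$ with sum $|g|$. We construct a semi-simple Frobenius manifold $M_g$ of dimension $s+2|g|$ with the following properties.
\begin{itemize}
\item The points of $M_g$ parametrize $|g|$-phase solutions of the hierarchy of $M$. Their Whitham equations are flows of the principal hierarchy of $M_g$ (Theorem~\ref{thm:whitham}).
\item The averaged Dubrovin--Zhang brackets are the brackets of hydrodynamic type of $M_g$ (Theorem~\ref{thm:brackets}).
\item The higher genus potentials of $M_g$ give all corrections to the Whitham approximation. Namely, a Fourier series of the total descendant potential of $M_g$ is a tau-function of the hierarchy of $M$ (Theorem~\ref{thm:fourier}).
\item If $M$ is conformal, then $M_g$ is conformal of the same charge, and its spectrum is that of $M$ together with $|g|$ copies of $\pm\frac12$ (Theorem~\ref{thm:conformal}). For a generic base point of $M$ it is analytic, and its Stokes matrix is given by a repetition rule (Theorem~\ref{thm:stokes}).
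\end{itemize}

The strategy is that of~\cite{BPS1,BPS2}: we start from KdV and move along the Givental orbit. The input for KdV is Dubrovin's construction together with a conjecture of Borot and Eynard~\cite{BE}, proved in~\cite{ABDKS}. We then let the $R$-matrix of the given CohFT act on the larger space that carries the averaged KdV hierarchies. The action of the loop group on Frobenius structures that we use is due to van de Leur and Givental~\cite{vdL,Gi2}, see also~\cite{CKS}. A related use of the Givental group, to transport the Hirota equations of KdV, appears in~\cite{CLPS}.

The hierarchies are formal series, and so are our solutions: they are power series in a long-wave parameter $\delta$ and a modulation parameter $\eps$. We do not prove that these series converge, or that they approximate solutions of a Cauchy problem. Convergence is established for $M_g$, and hence for the Whitham equations, in the conformal case.

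\subsection{Organization of the paper}
Section~2 fixes the conventions for the Givental formalism, the hierarchies and averaging. Section~3 puts the known results for KdV in the form that we need. In Section~4 we deform them, construct $M_g$ and prove the formula for the tau-function. Section~5 treats the averaged equations and brackets, and Section~6 the convergence and the Stokes matrix.

\section{Basic concepts}

\subsection{The Givental formalism}
We follow~\cite{Gi1,Gi2}. Let $W$ be a complex vector space with a non-degenerate symmetric form $(\,,\,)$, and let $*$ denote the adjoint. We write an element of $W((z^{-1}))$ as
\[
\ff=\sum_{k\ge0}q_kz^k+\sum_{k\ge0}p_k(-z)^{-k-1}.
\]
Latin indices $a,b,c$ stand for pairs $(f,k)$, where $f$ runs over a basis of $W$ and $k\ge0$. Expressions with a lower index $(f,k)$ are extended linearly in $f$. The components of $\ff$ are $q^a$ and $p_a$, and $\d_a=\d/\d q^a$. A series $A(z)$ is \emph{symplectic} if $A^*(-z)A(z)=1$.

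A series $r=\sum_{\ell\ge1}r_\ell z^\ell$ with $r^*(-z)+r(z)=0$ acts by $(q,p)\mapsto(\rho q+\sigma p,-\rho^Tp)$, where $\sigma$ is symmetric. Its quantization is
\begin{equation}\label{eq:rhat}
\hat r=-\sum_a(\rho q)^a\d_a-\frac\hbar2\sum_{a,b}\sigma^{ab}\d_a\d_b .
\end{equation}
We take $\hbar=1$ unless stated otherwise. For $K=K_0e^r$, with $K_0$ an isometry, put $(\hat KP)(q)=(e^{\hat r}P)(K_0^{-1}q)$. On polynomials $P$ this is compatible with products of such series.

For a symplectic $S=1+S_1z^{-1}+\dots$, the subspace $S^{-1}W[z]$ is the graph $p=Qq$ of the symmetric matrix given by
\begin{equation}\label{eq:Q}
\sum_{k,l\ge0}Q_{f,k;f',l}\,z_1^{-k}z_2^{-l}=\frac{(S(z_1)f,S(z_2)f')-(f,f')}{z_1^{-1}+z_2^{-1}} .
\end{equation}
In particular $Q_{f,k;f',0}=(S_{k+1}f,f')$. Put $(\hat S^{-1}P)(q)=e^{Q(q,q)/2}P([Sq]_+)$. The operators $\hat\ff$, which multiply by the linear function with coefficients $p(\ff)$ and subtract the derivative along $q(\ff)$, satisfy
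\begin{equation}\label{eq:heis}
\hat K\,\hat\ff=\widehat{K\ff}\,\hat K,\qquad \hat S^{-1}\,\hat\ff=\widehat{S^{-1}\ff}\,\hat S^{-1}.
\end{equation}

\subsection{Frobenius manifolds and their potentials}\label{sec:frob}
Our Frobenius manifolds have a flat unit. They are called conformal when they also have an Euler vector field.

Let $n=\dim W$. Let $\psi_1,\dots,\psi_n$ be an orthonormal basis of $W$ that depends on $u_1,\dots,u_n$, and let $\pi_j$ be the orthogonal projector onto $\psi_j$. Write $\d_j=\d/\d u_j$. Suppose that a symplectic series $S=1+O(z^{-1})$ satisfies
\begin{equation}\label{eq:dS}
z\,\d_jS=\pi_jS,\qquad j=1,\dots,n.
\end{equation}
For $a=(f,k)$ we put $\psi_{j,a}=(\psi_j,S_kf)$.

\begin{lemma}\label{lem:frob}
We have
\begin{equation}\label{eq:dQ}
\d_jQ_{ab}=\psi_{j,a}\psi_{j,b}.
\end{equation}
Let $\un\in W$ satisfy $(\psi_j,\un)\ne0$ for all $j$. Then $v=S_1\un$ is a system of flat coordinates of a semi-simple Frobenius manifold with metric $(\,,\,)$, unit $\un$, canonical coordinates $u_j$ and calibration $S$. Its principal hierarchy is
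\begin{equation}\label{eq:principal}
\frac{\d u_j}{\d T^a}=\frac{\psi_{j,a}}{(\psi_j,\un)}\,\frac{\d u_j}{\d X}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating~\eqref{eq:Q} gives~\eqref{eq:dQ}. The vectors $\d_jv=(\psi_j,\un)\psi_j$ form a basis and add up to $\un$. Declare them to be orthogonal idempotents. Then multiplication by $\d_j$ is $\pi_j=\d_jS_1$. So the totally symmetric tensor $(f\circ f',f'')$ is the derivative of $(S_1f',f'')$ along $f$, and it has a potential. The flow $\d v/\d T^{f,k}=\d_X(S_{k+1}f)$, expanded in the basis $\psi_j$, is~\eqref{eq:principal}.
\end{proof}

Let $G(z)\colon\C^n\to W$ be a symplectic power series such that $G(0)$ has columns $\psi_j$ and $G\,e^{\diag(u_j)/z}$ solves~\eqref{eq:dS}. Up to a scalar factor, Givental's total descendant potential is
\[
\cD=\hat S^{-1}\hat G\prod_{j=1}^nZ_{\rm KdV}.
\]
Here $Z_{\rm KdV}$ is the Witten--Kontsevich function of the dilaton shifted times. In the conformal case $G$ is fixed by homogeneity, and $\cD$ is the topological tau-function of~\cite{DZ}.

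We use $\cD$ through its expansions at the points of the genus zero cone. Choose $y_j\in z\C[[z]]$, $j=1,\dots,n$, with non-zero linear terms. With $\hbar=\eps^2$ in $Z_{\rm KdV}$, set
\[
\cW_y(\xi)=\prod_j\frac{Z_{\rm KdV}(y_j+\eps\xi_j)}{Z_{\rm KdV}(y_j)}.
\]
The genus zero potential vanishes to third order at $y_j$. Together with the dimension constraint, this shows that $\cW_y=1+O(\eps)$ is a power series in $\eps$ with polynomial coefficients. Define
\begin{equation}\label{eq:Duy}
\cD_{u,y}=\hat S^{-1}\hat G\,\cW_y .
\end{equation}
This is the expansion of $\cD$, with $\hbar=\eps^2$, in the displacement $\eps\xi$ from the point $S^{-1}Gy$ of the cone, with the exponential of an affine function of $\xi$ removed.

\subsection{The Dubrovin--Zhang hierarchy}\label{sec:DZ}
Fix a semi-simple CohFT with unit on a space $V$ of dimension $s$. Let $e_1,\dots,e_s$ be the orthonormal basis of normalized idempotents. The unit is $\un=\sum c_\alpha e_\alpha$ with all $c_\alpha\ne0$. By Teleman's theorem~\cite{Te} there is a symplectic series $R=e^r$ such that the partition function is $Z=e^{\hat r}Z_0$. Here $Z_0$ belongs to the degree zero part of the theory, $\hbar$ is a formal variable, and $q=t-z\un$ in~\eqref{eq:rhat}.

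Put $F=\hbar\log Z$, $\d_x=\d_{\un,0}$ and $w_{\alpha,k}=\d_x^{k+1}\d_{\alpha,0}F$. By the string equation, the $w_{\alpha,k}-c_\alpha\delta_{k,1}$ are formal coordinates on the space of times. Hence
\begin{equation}\label{eq:Omega}
\d_a\d_bF=\Omega_{ab}(w),
\end{equation}
where the Taylor coefficients of $\Omega_{ab}$ are universal polynomials in the correlators, and therefore in the entries of $r$. The polynomiality theorem~\cite{BPS1} (see also~\cite{BLS}) says that the coefficient of $\hbar^h$ in $\Omega_{ab}$ is a polynomial in the $w_{\alpha,k}$, $k\ge1$, homogeneous of degree $2h$ for $\deg w_{\alpha,k}=k$. The hierarchy and its conservation laws are
\begin{equation}\label{eq:hier}
\d_bw_{\alpha,0}=\d_x\Omega_{\alpha,0;b},\qquad \d_bh_a=\d_x\Omega_{ab},\qquad h_a:=\Omega_{\un,0;a}.
\end{equation}
Another choice of calibration only recombines the flows linearly.

\begin{lemma}\label{lem:scaling}
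Replacing $R(z)$ by $R(\delta z)$ replaces $\Omega_{\alpha,k;\beta,l}$ by
\[
\delta^{-k-l-1}\,\Omega_{\alpha,k;\beta,l}\big|_{w_{\gamma,i}\mapsto\delta^{1+i/2}w_{\gamma,i}}.
\]
This is a power series in $\delta$ whose coefficients are polynomials in $\hbar$ and the $w_{\gamma,i}$, $i\ge0$. At $\delta=0$ we get $s$ uncoupled KdV hierarchies.
\end{lemma}

\begin{proof}
The part of the CohFT of complex degree $d$ is multiplied by $\delta^d$. So the new partition function is $Z(\delta^{1-k}t_k;\delta^3\hbar)$. A monomial of $\Omega_{\alpha,k;\beta,l}$ that contains $\hbar^h$ and $N$ factors $w_{\gamma,i}$ has $\sum i=2h$, and it gets multiplied by $\delta^{N+h-k-l-1}$. Each exponent occurs for finitely many monomials. Negative exponents do not occur, because the coefficients are polynomial in the entries of $r(\delta z)$. At $\delta=0$ the partition function is $Z_0$, a product of rescaled Witten--Kontsevich functions.
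\end{proof}

Thus the hierarchy of $R(\delta z)$ is the original one, written for waves of amplitude $\delta$ and length $\delta^{-1/2}$. \emph{From now on $R$, $r$ and $\Omega_{ab}$ refer to this rescaled theory}, so $R_k$ contains the factor $\delta^k$.

Let $\cK$ be a commutative $\C$-algebra. An invertible $\tau\in\cK[[t]][[\delta]]$ is a \emph{tau-function} if~\eqref{eq:Omega} holds with $\hbar=1$, $F=\log\tau$ and $w_{\alpha,k}=\d_x^{k+1}\d_{\alpha,0}\log\tau$. Then $w$ solves~\eqref{eq:hier}. For $R=1$, any product $\prod_\alpha\tau_\alpha(t^{\alpha,0},t^{\alpha,1},\dots)$ of tau-functions of the KdV hierarchy is a tau-function.

\subsection{Whitham averaging}\label{sec:averaging}
Consider a family of solutions of~\eqref{eq:hier}, with parameters $u$, that depend on the times only through a linear motion of a point $\phi$ of a torus. Let $\langle\cdot\rangle$ be the mean value over the torus, taken in each order in $\delta$. The \emph{Whitham equations} for $u(X,T)$ are the averaged conservation laws
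\begin{equation}\label{eq:whitham}
\frac{\d\langle h_a\rangle}{\d T^b}=\frac{\d\langle\Omega_{ab}\rangle}{\d X}.
\end{equation}

Suppose that the $\int h_a\,dx$ commute for a local Poisson bracket. The bracket $\{h_a(x),h_b(x')\}$ is the kernel of an operator $A_{ab}=\sum_kA^k_{ab}\d_x^k$ with $A^0_{ab}=\d_x\Phi_{ab}$ for some $\Phi_{ab}$. The \emph{Dubrovin--Novikov average}~\cite{DN,MN} prescribes the bracket of $\langle h_a\rangle$ and $\langle h_b\rangle$ to be the kernel of
\begin{equation}\label{eq:DN}
\langle A^1_{ab}\rangle\,\d_X+\frac{\d\langle\Phi_{ab}\rangle}{\d X}.
\end{equation}

\section{The KdV hierarchy}\label{sec:KdV}

In this section $s=1$ and $R=1$, and $g$ is a single integer. The material is known, and our purpose is to fix the normalizations.

\subsection{The calibration}
Let $C$ be the double cover of the $\lambda$-line branched at $\infty$ and at $u_1,\dots,u_{2g+1}$. The point $u$ varies in a small ball centered at a real point with $u_1>\dots>u_{2g+1}$. Take the $a$-cycles around the segments $[u_{2l+1},u_{2l}]$, $l=1,\dots,g$, and the standard dual cycles $b_l$. Let $B$ be the bidifferential of the second kind with zero $a$-periods. At the $j$-th ramification point we evaluate differentials in the coordinate $\zeta$ with $\lambda=u_j+\zeta^2/2$. Let $B_j$ be the result of evaluating one argument of $B$ there, and let $\beta_{jk}$, $j\ne k$, be the value of $B_j$ at the $k$-th point.

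Besides the $b_l$ we use the generalized cycles $\gamma_k$, $k\ge0$:
\[
\oint_{\gamma_k}\omega=-\Res_\infty\frac{(2\lambda)^{k+1/2}}{(2k+1)!!}\,\omega .
\]
For cycles $\Gamma,\Gamma'$ of either kind put $\varphi_{j,\Gamma}=\oint_\Gamma B_j$ and $\Pi_{\Gamma\Gamma'}=\oint_\Gamma\oint_{\Gamma'}B$. Rauch's formula $\d_jB=B_j\otimes B_j$ and translation of $\lambda$ give
\begin{gather}
\d_j\Pi_{\Gamma\Gamma'}=\varphi_{j,\Gamma}\varphi_{j,\Gamma'},\qquad
\d_k\varphi_{j,\Gamma}=\beta_{jk}\varphi_{k,\Gamma}\quad(k\ne j),\label{eq:rauch}\\
\sum_i\d_i\varphi_{j,\gamma_k}=\varphi_{j,\gamma_{k-1}},\qquad
\sum_i\d_i\varphi_{j,b_l}=0,\qquad
\sum_i\d_i\Pi_{\gamma_0\gamma_0}=1,\notag
\end{gather}
where $\varphi_{j,\gamma_{-1}}=0$. The degree of a homogeneous function is its eigenvalue under $\sum u_j\d_j$. The functions $\varphi_{j,\gamma_k}$ and $\varphi_{j,b_l}$ have degrees $k$ and $-\frac12$, and the $\Pi_{\Gamma\Gamma'}$ are homogeneous as well.

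The $\beta_{jk}$ solve the Darboux--Egoroff system~\cite{Du2}. So the equations
\[
\d_kf_j=\beta_{jk}f_k\quad(k\neq j),\qquad \sum_i\d_if_j=0
\]
have a space of solutions $W$ of dimension $2g+1$, on which $(f,f')=\sum f_jf'_j$ is constant and non-degenerate. The formula $(\psi_j,f)=f_j$ defines an orthonormal basis $\psi_j$. The field $\sum u_j\d_j$ acts on $W$ by a skew-symmetric operator $\mu'$.

The vector $e=(\varphi_{j,\gamma_0})_j$ satisfies $(e,e)=1$ and $\mu'e=0$. The vectors $\nu_l=(\varphi_{j,b_l})_j$ have eigenvalue $-\frac12$. They are independent, since a non-zero holomorphic differential cannot vanish at $2g+1$ points. By skew-symmetry, $W$ is the sum of $\C e$ and two eigenspaces of dimension $g$ with eigenvalues $\mp\frac12$.

\begin{lemma}\label{lem:KdV}
There is a symplectic solution $S$ of~\eqref{eq:dS} with the following properties.
\begin{enumerate}
\item $(z\d_z+\sum u_j\d_j)S=[S,\mu']$.
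\item If the indices $(e,k)$ and $(\nu_l,0)$ are identified with $\gamma_k$ and $b_l$, then $\psi_{j,\Gamma}=\varphi_{j,\Gamma}$ and $Q_{\Gamma\Gamma'}=\Pi_{\Gamma\Gamma'}$.
\item All $(\psi_j,e)$ are non-zero, and the matrix $(\psi_{j,(e,k)})_{j,k}$ has rank $2g+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\d_k\pi_j=\d_j\pi_k$ and $[\pi_j,\pi_k]=0$, so the equations $\d_jS_k=\pi_jS_{k-1}$ can be solved successively. Let $f,f'$ be eigenvectors of $\mu'$ with eigenvalues $d,d'$. Property (1) asks that $(S_kf,f')$ have degree $k+d+d'$. A closed form of non-zero degree has exactly one primitive of that degree. Degree zero occurs only for $k=1$ and $d=d'=-\frac12$, and there we set $(S_1\nu_l,\nu_{l'})=\Pi_{b_lb_{l'}}$. The product $S^*(-z)S(z)$ does not depend on $u$. By homogeneity it can differ from $1$ only by the skew part of $\Pi_{b_lb_{l'}}$, which is zero.

By induction on $k\ge1$, the difference $\psi_{j,(e,k)}-\varphi_{j,\gamma_k}$ is an element of $W$ of degree $k$, so it vanishes. By~\eqref{eq:dQ} and~\eqref{eq:rauch}, $Q_{\Gamma\Gamma'}-\Pi_{\Gamma\Gamma'}$ is then constant. It vanishes by homogeneity or by our choice of $S_1$.

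For real $u$, the differential $\oint_{\gamma_0}B$ equals $P(\lambda)\,d\lambda/\sqrt{\prod(\lambda-u_j)}$ for a real polynomial $P$ of degree $g$. Its $a$-periods vanish, so $P$ has a root inside each of the $g$ segments and none at the $u_j$. Hence $(\psi_j,e)\ne0$ on a small ball. Finally, suppose that $\sum_jx_j\varphi_{j,\gamma_k}=0$ for all $k$. The differential $\sum x_jB_j$ is odd under the hyperelliptic involution, so its Taylor series at $\infty$ is zero. Hence it is zero, and its double poles give $x_j=0$.
\end{proof}

For real $u$ the matrix $\Pi_{b_lb_{l'}}$ is real and negative definite. By Poisson summation,
\begin{equation}\label{eq:theta}
\theta(\phi;\Pi)=\sum_{m\in\Z^g}\exp\Big(\frac12\sum_{l,l'}\Pi_{b_lb_{l'}}m_lm_{l'}+\ii\,m\cdot\phi\Big)
\end{equation}
is positive for real $\phi$. We take the ball so small that $\theta$ has no real zeros.

\subsection{The tau-function}
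Let $G$ be the homogeneous series of Section~\ref{sec:frob} for this Frobenius manifold, so that $(z\d_z+\sum u_j\d_j+\mu')G=0$. We identify $m\in\Z^g$ with $\sum m_l\nu_l\in W$, and the times $t$ with $\sum t^kez^k$.

\begin{theorem}[\cite{ABDKS}]\label{thm:BE}
For all $u$ and $y$, the series
\begin{equation}\label{eq:tau0}
\sum_{m\in\Z^g}e^{\ii m\cdot\phi}\,\cD_{u,y}(t+m)
\end{equation}
is a tau-function of the KdV hierarchy.
\end{theorem}

The result is stated in~\cite{ABDKS} in terms of topological recursion, so we recall the dictionary. Let $\omega_{h,N}$ be the differentials of the recursion on $C$ with the function $\lambda$ and the kernel $B$. The odd jets of the second function of the spectral curve at the ramification points correspond to $y$; each order in $\eps$ involves finitely many of them. By~\cite{Ey,DOSS} and~\cite[Theorem~3]{DNOPS}, the Taylor coefficients of $\log\hat G\cW_y$ in the basis $\psi_jz^k$ are the coefficients of $\sum_h\eps^{2h-2+N}\omega_{h,N}$, $2h-2+N>0$, in the basis
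\[
\chi_{j,k}=\Big(-d\circ\frac1{d\lambda}\Big)^kB_j .
\]
Let $\Gamma=\sum t^k\gamma_k+\sum m_lb_l$. Integration by parts and Lemma~\ref{lem:KdV} show that $\oint_\Gamma\chi_{j,k}$ is the coefficient of $\psi_jz^k$ in $S\cdot(t+m)$. Up to a constant factor, \eqref{eq:tau0} is therefore
\[
\sum_m\exp\Big(\ii m\cdot\phi+\frac12\oint_\Gamma\oint_\Gamma B+\sum_{\substack{N\ge1\\2h-2+N>0}}\frac{\eps^{2h-2+N}}{N!}\oint_\Gamma\!\cdots\!\oint_\Gamma\omega_{h,N}\Big).
\]
This is the non-perturbative partition function of~\cite{EM,BE}, with trivial theta characteristic and with KP times attached to the coordinate $(2\lambda)^{-1/2}$. It is a KP tau-function by~\cite{ABDKS}. The hyperelliptic symmetry makes it independent of the even KP times. At $\eps=0$ it is the classical finite-gap tau-function.

\section{Deformation of the KdV data}

We return to an arbitrary semi-simple CohFT and fix $g=(g_1,\dots,g_s)$.

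\subsection{Deformation of tau-functions}
We first check that the deformation formula of~\cite{BPS1} carries all tau-functions along, and not only the topological one.

\begin{proposition}\label{prop:transfer}
Let $\tau_0\in\cK[[t]]$ be a product of $s$ KdV tau-functions. Then $e^{\hat r}\tau_0$, with $q=t$ and $\hbar=1$ in~\eqref{eq:rhat}, is a tau-function of the hierarchy~\eqref{eq:hier}.
\end{proposition}

\begin{proof}
Consider the path $e^{\eta r}$ and the corresponding functions $\Omega_{ab}(w;\eta)$. In each order in $\delta$ everything is polynomial in $\eta$. Let $F$ be either $\hbar\log e^{\eta\hat r}Z_0$ or $\log e^{\eta\hat r}\tau_0$, and write $F_I$ for its derivative with multi-index $I$. In both cases
\[
\d_\eta F=-\sum(\rho q)^aF_a-\frac12\sum\sigma^{ab}(F_aF_b+\hbar F_{ab}).
\]
Differentiating, we get for $|I|\ge2$
\begin{equation}\label{eq:FI}
(\d_\eta+\mathcal X)F_I=\cP_I(F),\qquad \mathcal X=\sum_b\Big((\rho q)^b+\sum_a\sigma^{ab}F_a\Big)\d_b .
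\end{equation}
In each order in $\delta$, the expression $\cP_I$ is a polynomial with constant coefficients in $\hbar$ and the $F_J$ with $|J|\ge2$. It is the same in both cases, since the shift of $q$ enters only $\mathcal X$. Each $w_{\gamma,k}$ is a linear combination of the $F_I$. Let $\cP_{[\gamma,k]}$ be the same combination of the $\cP_I$.

For the partition function we have $F_J=\Omega_J(w)$, where $\Omega_J$ is obtained from some $\Omega_{ab}$ by applying the flows~\eqref{eq:hier}. Apply $\d_\eta+\mathcal X$ to~\eqref{eq:Omega}. Since the $w_{\gamma,k}$ are coordinates, we obtain the identity
\begin{equation}\label{eq:defOmega}
\cP_{ab}(\Omega)=\d_\eta\Omega_{ab}+\sum_{\gamma,k}\frac{\d\Omega_{ab}}{\d w_{\gamma,k}}\,\cP_{[\gamma,k]}(\Omega)
\end{equation}
between differential polynomials. This is the deformation formula of~\cite{BPS1}.

Now take $F=\log e^{\eta\hat r}\tau_0$ and put $\cE_{ab}=F_{ab}-\Omega_{ab}(w)$. These series vanish at $\eta=0$. Suppose that they all vanish modulo $\eta^N$, $N\ge1$. Then $w$ solves~\eqref{eq:hier} modulo $\eta^N$, so $F_J\equiv\Omega_J(w)$ for all $|J|\ge2$. By~\eqref{eq:FI} and~\eqref{eq:defOmega},
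\[
(\d_\eta+\mathcal X)\cE_{ab}=\cP_{ab}(F)-\d_\eta\Omega_{ab}-\sum_{\gamma,k}\frac{\d\Omega_{ab}}{\d w_{\gamma,k}}\,\cP_{[\gamma,k]}(F)\equiv0\pmod{\eta^N}.
\]
Also $\mathcal X\cE_{ab}\equiv0$. Hence $\cE_{ab}$ vanishes modulo $\eta^{N+1}$, and by induction it is zero.
\end{proof}

\subsection{Deformation of the Frobenius structure}
For each $\alpha$ take the data of Section~\ref{sec:KdV} in genus $g_\alpha$, and call the resulting space $W_\alpha$. From now on $W$, $S$, $G$, $Q$, $\mu'$, $\psi_j$ and $\nu_l$ refer to the direct sum of these data. So $j=1,\dots,s+2|g|$ and $l=1,\dots,|g|$. We write $\alpha(j)$ for the summand to which $u_j$ belongs, and $\cO$ for the ring of holomorphic functions on the product of the balls.

Identify $e_\alpha\in V$ with the vector $e\in W_\alpha$. This gives an orthogonal decomposition $W=V\oplus W'$, where $\mu'$ vanishes on $V$ and has eigenvalues $\pm\frac12$ on $W'$. We extend $R$ to $W$ by the identity on $W'$.

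\begin{proposition}\label{prop:birkhoff}
There are unique series
\[
\tilde S\in1+z^{-1}\End(W)\otimes\cO[[z^{-1}]][[\delta]],\qquad K\in1+\delta\End(W)\otimes\cO[z][[\delta]]
\]
such that
\begin{equation}\label{eq:birkhoff}
\tilde S\,R=K\,S .
\end{equation}
They are symplectic. The series $\tilde S$ satisfies~\eqref{eq:dS} for the projectors $\tilde\pi_j$ onto the orthonormal basis $\tilde\psi_j=K_0\psi_j$, where $K_0=K|_{z=0}$. So does $\tilde Ge^{\diag(u_j)/z}$, where $\tilde G=KG$.
\end{proposition}

\begin{proof}
In order $\delta^N$, equation~\eqref{eq:birkhoff} prescribes $\tilde S^{(N)}S^{-1}-K^{(N)}$ in terms of lower orders. Separating negative and non-negative powers of $z$ determines both unknowns. The involution $A\mapsto A^*(-z)^{-1}$ fixes $R$ and $S$ and preserves the two groups, so by uniqueness it fixes $\tilde S$ and $K$. Since $R$ does not depend on $u$,
\[
\d_j\tilde S\,\tilde S^{-1}=\d_jK\,K^{-1}+z^{-1}K\pi_jK^{-1}.
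\]
The left hand side contains only negative powers of $z$. So both sides equal $z^{-1}K_0\pi_jK_0^{-1}=z^{-1}\tilde\pi_j$. This also gives $z\d_jK=\tilde\pi_jK-K\pi_j$, which implies the last claim.
\end{proof}

At $\delta=0$ we have $(\tilde\psi_j,\un)=c_{\alpha(j)}(\psi_j,e_{\alpha(j)})\ne0$. So Lemma~\ref{lem:frob} applies to $\tilde S$ and the unit $\un\in V$ of the CohFT. We denote the resulting Frobenius manifold over $\C[[\delta]]$ by $M_g$. Its matrix~\eqref{eq:Q} is $\tilde Q$, and $\tilde\cD_{u,y}$ is its potential~\eqref{eq:Duy}, formed with $\tilde S$ and $\tilde G$. For $g=0$ this is the usual reconstruction of $M$ from $R$.

\subsection{The Fourier series}
The following theorem describes modulated multi-phase solutions to all orders. We take for $\cK$ the algebra of power series in $\eps$ with coefficients smooth functions of $\phi\in(\mathbb R/2\pi\Z)^{|g|}$.

\begin{theorem}\label{thm:fourier}
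For all $u$ and $y$, the series
\begin{equation}\label{eq:tau}
\tau(t)=\sum_{m\in\Z^{|g|}}e^{\ii m\cdot\phi}\,\tilde\cD_{u,y}(t+m),\qquad t\in V[z],
\end{equation}
is a tau-function of the Dubrovin--Zhang hierarchy~\eqref{eq:hier}.
\end{theorem}

\begin{proof}
Consider the operators $A=e^{\hat r}\hat S^{-1}$ and $A'=\hat{\tilde S}^{-1}\hat K$ on polynomials. We have $RS^{-1}=\tilde S^{-1}K$, so by~\eqref{eq:heis} both of them intertwine $\hat\ff$ with $\widehat{RS^{-1}\ff}$. In particular $A1$ is annihilated by $\hat\ff$ for all $\ff$ in $RS^{-1}W[z]=\tilde S^{-1}W[z]$, which is the graph of $\tilde Q$. This means that $A1=\kappa\,e^{\tilde Q/2}=\kappa A'1$ for a scalar $\kappa=1+O(\delta)$. Every polynomial is obtained from $1$ by applying operators $\hat\ff$, so $A=\kappa A'$. Applied to $\hat G\cW_y$, this gives
\begin{equation}\label{eq:RD}
e^{\hat r}\cD_{u,y}=\kappa\,\tilde\cD_{u,y}.
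\end{equation}

In each order in $\eps$ and $\delta$, both sides of~\eqref{eq:RD} are $e^{Q(\xi,\xi)/2}$ times a series of bounded degree in $\xi$. So we may put $\xi=t+m$ and sum over $m$. Each Taylor coefficient of the sum is a finite combination of derivatives of the theta function. The operator $\hat r$ involves only the variables in $V[z]$, so it commutes with this substitution and summation. Therefore
\[
\tau=\kappa^{-1}e^{\hat r}\sum_me^{\ii m\cdot\phi}\,\cD_{u,y}(t+m).
\]
By Theorem~\ref{thm:BE}, the last sum is a product of $s$ KdV tau-functions. It is invertible because~\eqref{eq:theta} has no real zeros. Proposition~\ref{prop:transfer} completes the proof.
\end{proof}

Recall that $\tilde\cD_{u,y}$ is an expansion of the total descendant potential $\tilde\cD$ of $M_g$. The affine exponential dropped in~\eqref{eq:Duy} only shifts $\phi$ and adds an affine function to $\log\tau$. In the slow times $T=\eps t$, formula~\eqref{eq:tau} is thus the expansion of $\sum_me^{\ii m\cdot\phi}\tilde\cD(T+\eps m)$ about a point of the cone. In this sense the Dubrovin--Zhang hierarchy of $M_g$, with $\hbar=\eps^2$, is the modulation theory of the hierarchy of $M$.

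\section{The averaged hierarchy}

\subsection{The equations}
At $\eps=0$ the tau-function~\eqref{eq:tau} is
\begin{equation}\label{eq:finitegap}
\tau=e^{\tilde Q(t,t)/2}\,\tilde\theta\Big(\phi+\sum_at^a\varpi_a\Big),\qquad(\varpi_a)_l=-\ii\,\tilde Q_{a;\nu_l,0},
\end{equation}
where $\tilde\theta$ is the theta function~\eqref{eq:theta} with the matrix $\tilde Q_{\nu_l,0;\nu_{l'},0}$. This is a family of $|g|$-phase solutions in the sense of Section~\ref{sec:averaging}, parametrized by $u\in M_g$.

\begin{theorem}\label{thm:whitham}
For the solutions~\eqref{eq:finitegap} we have $\langle\Omega_{ab}\rangle=\tilde Q_{ab}$. The Whitham equations~\eqref{eq:whitham} are equivalent to the flows~\eqref{eq:principal} of the principal hierarchy of $M_g$ with indices $(e_\alpha,k)$. In particular, the canonical coordinates of $M_g$ are Riemann invariants for them. The mean values $\langle w_{\alpha,0}\rangle$ and the wave numbers are flat coordinates on $M_g$.
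\end{theorem}

\begin{proof}
By Theorem~\ref{thm:fourier},
\[
\Omega_{ab}(w)=\tilde Q_{ab}+(\varpi_a\cdot\d_\phi)(\varpi_b\cdot\d_\phi)\log\tilde\theta ,
\]
and the second summand has mean zero. By~\eqref{eq:dQ}, the equations~\eqref{eq:whitham} become
\[
\sum_j\tilde\psi_{j,a}\Big((\tilde\psi_j,\un)\frac{\d u_j}{\d T^b}-\tilde\psi_{j,b}\frac{\d u_j}{\d X}\Big)=0\qquad\text{for all }a=(e_\alpha,k).
\]
By Lemma~\ref{lem:KdV}(3), the matrix $(\tilde\psi_{j,a})$ has a minor of size $s+2|g|$ that is non-zero at $\delta=0$, and hence invertible. So the expression in parentheses vanishes for each $j$, which is~\eqref{eq:principal}. Finally, $\langle w_{\alpha,0}\rangle=(v,e_\alpha)$ and $(\varpi_{\un,0})_l=-\ii(v,\nu_l)$, where $v=\tilde S_1\un$.
\end{proof}

The proof also shows that the differentials $d\langle h_a\rangle$ span the cotangent spaces of $M_g$.

\subsection{The Euler vector field}
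Suppose that the CohFT is conformal of charge $d$, with grading operator $\mu$, so that $\mu\un=-\frac d2\un$. Let $u^0_\alpha$ be the eigenvalues of multiplication by the Euler field at the origin. For the rescaled theory this multiplication is $U=\diag(u^0_\alpha/\delta)$. The $R$-matrix satisfies $[R_{k+1},U]=(k+\mu)R_k$, see~\cite{Te}. Equivalently,
\begin{equation}\label{eq:Rhom}
(z\d_z+\mu+U/z)\circ R=R\circ(z\d_z+U/z).
\end{equation}
We extend $U$ to $W$ as the scalar $u_\alpha^0/\delta$ on $W_\alpha$, and $\mu$ by zero on $W'$. Put
\[
\tilde\mu=\mu+\mu',\qquad E=\sum_j\big(u_j+u^0_{\alpha(j)}/\delta\big)\d_j .
\]

\begin{theorem}\label{thm:conformal}
The Frobenius manifold $M_g$ is conformal of charge $d$, with Euler field $E$ and grading operator $\tilde\mu$. We have
\begin{equation}\label{eq:Shom}
(z\d_z+E)\tilde S=[\tilde S,\tilde\mu]+\tilde SU/z,\qquad(z\d_z+E+\tilde\mu)\tilde G=0 .
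\end{equation}
In particular, $\tilde\cD$ is the potential canonically attached to $M_g$ in~\cite{Gi1,DZ}.
\end{theorem}

\begin{proof}
Put $\nabla=z\d_z+E$. The sum of the $\pi_j$ with $\alpha(j)=\alpha$ is the projector onto $W_\alpha$. So Lemma~\ref{lem:KdV}(1) and~\eqref{eq:dS} give
\begin{equation}\label{eq:S0hom}
(\nabla+\mu')\circ S=S\circ(\nabla+\mu'+U/z).
\end{equation}
The series $R$ commutes with $\mu'$ and $E$. Combining~\eqref{eq:birkhoff}, \eqref{eq:Rhom} and~\eqref{eq:S0hom}, we find
\[
K\circ(\nabla+\mu')\circ K^{-1}=\tilde S\circ(\nabla+\tilde\mu+U/z)\circ\tilde S^{-1}.
\]
After subtracting $\nabla$, the left hand side has no negative powers of $z$, while the right hand side is $\tilde\mu+O(z^{-1})$. So both sides equal $\nabla+\tilde\mu$. This proves~\eqref{eq:Shom}, since $(\nabla+\mu')G=0$.

The coefficient of $z^{-1}$ in the first equation is $E\tilde S_1=\tilde S_1+[\tilde S_1,\tilde\mu]+U$. Applied to $\un$ it gives $Ev=(1-\frac d2-\tilde\mu)v+U\un$. Together with the form of $E$ in canonical coordinates, this says that $E$ is an Euler field of charge $d$ with grading operator $\tilde\mu$.
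\end{proof}

\subsection{The brackets}
The Dubrovin--Zhang brackets are the images of the brackets of hydrodynamic type of $M$ under the quasi-Miura transformation. The first one is polynomial by~\cite{BPS1,BPS2}, and the second one, defined in the conformal case, by~\cite{LWZ}. As in Lemma~\ref{lem:scaling}, each order in $\delta$ is an operator of finite order with polynomial coefficients. So both brackets can be averaged.

\begin{theorem}\label{thm:brackets}
The Dubrovin--Novikov average of the first Dubrovin--Zhang bracket over the solutions~\eqref{eq:finitegap} is the bracket defined by the flat metric of $M_g$. In the conformal case, the average of the second bracket is the bracket defined by the intersection form of $M_g$.
\end{theorem}

\begin{proof}
For either bracket, $\int h_b\,dx$ generates a constant combination $\sum_c\Lambda_b^c\d_c$ of the flows. For $b=(f,k)$ this combination is, respectively,
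\begin{equation}\label{eq:Lambda}
\d_{f,k-1}\qquad\text{and}\qquad\d_{(k+\frac12+\mu)f,k}+\d_{Uf,k-1},
\end{equation}
where $\d_{f,-1}=0$. These are the recursion relations of~\cite{DZ}. In genus zero they follow from~\eqref{eq:dS} and~\eqref{eq:Shom} for $g=0$, and the quasi-Miura transformation preserves them. Since $\tilde\mu$ and $U$ preserve $V$, the same relations hold on $M_g$ for the densities $\tilde Q_{\un,0;f,k}$ with $f\in V$.

By~\eqref{eq:hier} we can take $\Phi_{ab}=\sum_c\Lambda_b^c\Omega_{ac}$. Skew-symmetry of the bracket gives
\[
A^0_{ba}=-A^0_{ab}+\d_xA^1_{ab}-\d_x^2A^2_{ab}+\dots,
\]
and therefore
\[
A^1_{ab}=\Phi_{ab}+\Phi_{ba}+C_{ab}+\d_x(\dots)
\]
with constants $C_{ab}$. We evaluate at the point where all $w_{\gamma,k}$ vanish. There $\Omega_{ab}=0$, and $A^1_{ab}$ reduces to its genus zero part. So $C_{f,k;f',l}=0$ unless $k=l=0$, in which case it equals $(f,f')$ for the first bracket and $(Uf,f')$ for the second. By Theorem~\ref{thm:whitham}, the averaged operator~\eqref{eq:DN} is
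\begin{equation}\label{eq:avbracket}
\Big(\sum_c\big(\Lambda_b^c\tilde Q_{ac}+\Lambda_a^c\tilde Q_{bc}\big)+C_{ab}\Big)\d_X+\frac{\d}{\d X}\Big(\sum_c\Lambda_b^c\tilde Q_{ac}\Big).
\end{equation}

Now compute the bracket of $\tilde Q_{\un,0;a}$ and $\tilde Q_{\un,0;b}$ on $M_g$. Its term of order zero agrees with~\eqref{eq:avbracket}, because~\eqref{eq:Lambda} holds on $M_g$. Its leading term is the metric, or the intersection form, evaluated on the gradients $\sum_j\tilde\psi_{j,a}\tilde\psi_j$ and $\sum_j\tilde\psi_{j,b}\tilde\psi_j$. By~\eqref{eq:dQ} this is $\sum_j\d_j\tilde Q_{ab}$, or $E\tilde Q_{ab}$. Apply the operators $\sum_j\d_j$ and $z_1\d_{z_1}+z_2\d_{z_2}+E$ to~\eqref{eq:Q}, and use $\sum_j\d_j\tilde S=\tilde S/z$ and~\eqref{eq:Shom}. In each case the result is the leading coefficient of~\eqref{eq:avbracket}. Since the $d\langle h_a\rangle$ span the cotangent spaces, the brackets coincide.
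\end{proof}

\section{Convergence and the Stokes matrix}

In this section the CohFT is conformal and the $u^0_\alpha$ are distinct. The letter $C$ denotes constants that do not depend on $\delta$, on the indices, or on $u$ in a slightly smaller product of balls.

\subsection{Convergence}
The series $R$ is in general divergent. Its factorial growth is compensated by the factorial decay of $S$.

\begin{proposition}\label{prop:conv}
There is $\delta_0>0$ such that all $\tilde Q_{ab}$ converge for $|\delta|<\delta_0$, and $|\tilde S_k|\le C^k/k!$. Thus $M_g$ is an analytic Frobenius manifold for small $\delta\neq0$.
\end{proposition}

\begin{proof}
The entries of $S_k$ have degree at least $k-1$, and $\sum u_j\d_jS_k=(\sum u_j\pi_j)S_{k-1}$. Hence $|S_k|\le C^k/k!$. By~\eqref{eq:Q}, the block of $Q$ in position $(k,l)$ satisfies
\[
|Q_{kl}|\le\frac{C^{k+l+1}}{k!\,l!}.
\]
The recursion for $R$ gives $|R_k|\le(C|\delta|)^kk!$, and the same bound holds for $R^{-1}=R^*(-z)$.

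The series $R$ acts by $(q,p)\mapsto(L(q+Np),(L^{-1})^Tp)$, where $L$ is multiplication by $R$ on $W[z]$. The block $N^{kl}$ is a signed sum of products $(R^{-1})_iR_{k+l+1-i}$, so
\[
|N^{kl}|\le(C|\delta|)^{k+l+1}k!\,l!.
\]
By~\eqref{eq:birkhoff}, $R$ maps the graph of $Q$ to the graph of $\tilde Q$. Thus
\[
\tilde Q=(L^{-1})^T\,(Q-QNQ+QNQNQ-\dots)\,L^{-1}.
\]
In each summation over an inner index the factorials cancel and leave a geometric series with ratio $C|\delta|$. Each occurrence of $N$ contributes one more factor $C|\delta|$. So for small $\delta$ the series converges absolutely, and $\tilde Q$ obeys a bound of the same form as $Q$. It remains to recall that $\tilde Q_{f,k;f',0}=(\tilde S_{k+1}f,f')$.
\end{proof}

\subsection{The repetition rule}
We recall the definition of the Stokes matrix~\cite{Du3}. At a point of a conformal Frobenius manifold, let $\cU$ be multiplication by the Euler field, and suppose that its eigenvalues $\lambda_j$ are distinct. Consider the equation
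\begin{equation}\label{eq:ODE}
(z\d_z+\mu+\cU/z)\,Y=0 .
\end{equation}
Choose a line through $0$ that contains no Stokes ray. Let $\Sigma_+$ and $\Sigma_-=e^{\pi\ii}\Sigma_+$ be slight enlargements of the two half-planes. In each of them there is a unique solution $Y_\pm=(\Psi+O(z))e^{\diag(\lambda_j)/z}$, where the columns of $\Psi$ are the normalized idempotents. These solutions satisfy
\begin{equation}\label{eq:orth}
Y_-(e^{\pi\ii}z)^*\,Y_+(z)=1 .
\end{equation}
The Stokes matrix is defined by $Y_-=Y_+\St$ on the overlap of the sectors in the universal cover of $\C^*$. It is unipotent and triangular for a suitable order of the $\lambda_j$, so it is determined by $\St+\St^T$.

Let $\St$ be the Stokes matrix of $M$ at the origin, for a generic line. Let $\tilde\St$ be the Stokes matrix of $M_g$ for the same line and small $\delta>0$.

\begin{theorem}\label{thm:stokes}
For a suitable choice of the signs of the $\tilde\psi_j$, we have
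\[
(\tilde\St+\tilde\St^T)_{jk}=(\St+\St^T)_{\alpha(j)\alpha(k)}\qquad\text{for all }j,k.
\]
\end{theorem}

\begin{proof}
Let $Y_\pm=R_\pm e^{U/z}$ be the solutions for $M$. We extend $R_\pm$ to $W$ by the identity on $W'$. These functions depend only on $\delta z$, and they have $R$ as their Gevrey expansion~\cite{Ba}. So for $z\in\Sigma_\pm$, $|z|\le1$, and all $N\ge0$,
\begin{equation}\label{eq:gevrey}
\Big|R_\pm(z)-\sum_{k\le N}R_kz^k\Big|\le(C\delta)^{N+1}(N+1)!\,|z|^{N+1}.
\end{equation}

We claim that
\begin{equation}\label{eq:Kpm}
K_\pm:=\tilde S\,R_\pm S^{-1}=K_0+O(z)\qquad\text{as }z\to0\text{ in }\Sigma_\pm .
\end{equation}
Write $K_\pm=\sum_{i,i'}z^{-i-i'}\tilde S_iR_\pm(S^{-1})_{i'}$, and in each term truncate $R_\pm$ at $N=i+i'$. We have
\[
\sum_{i+i'=N}|\tilde S_i|\,|(S^{-1})_{i'}|\le C^N/N!.
\]
So by~\eqref{eq:gevrey} the remainders add up to $O(z)$ when $\delta$ is small. The truncated terms form an absolutely convergent series, whose sum is the part of $\tilde SRS^{-1}$ with non-positive powers of $z$. Its coefficients are holomorphic in $\delta$, so by~\eqref{eq:birkhoff} this part equals $K_0$. This proves~\eqref{eq:Kpm}.

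Let $Y^0_\pm$ be the direct sum of the canonical solutions for the $s$ hyperelliptic summands, with $\mu'$ and $\cU=\sum(u_j+u^0_{\alpha(j)}/\delta)\pi_j$ in~\eqref{eq:ODE}. By~\eqref{eq:S0hom},
\[
Y^0_\pm=S\,z^{-\mu'}e^{U/z}\,H_\pm
\]
for matrices $H_\pm$ that do not depend on $z$. The $j$-th column of $H_\pm$ lies in $W_{\alpha(j)}$. Equation~\eqref{eq:orth} for $Y^0_\pm$ gives $H_+^{-1}=H_-^*e^{\pi\ii\mu'}$. Consider
\[
K_\pm Y_\pm^0=\tilde S\,\big(Y_\pm\oplus z^{-\mu'}e^{U/z}\big)H_\pm ,
\]
where the direct sum refers to $W=V\oplus W'$. By~\eqref{eq:Shom}, the right hand side solves~\eqref{eq:ODE} for $M_g$. By~\eqref{eq:Kpm}, the left hand side has the asymptotics of the canonical solution. Therefore
\[
\tilde\St=H_+^{-1}(\St\oplus1)H_-=H_-^*\big(\St\oplus e^{\pi\ii\mu'}\big)H_- .
\]
The adjoint of $e^{\pi\ii\mu'}$ is $e^{-\pi\ii\mu'}$, and $\cos\pi\mu'=0$ on $W'$. Hence
\[
\tilde\St+\tilde\St^T=H_-^*\big((\St+\St^T)\oplus0\big)H_- .
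\]
The projection to $V$ of the $j$-th column of $H_-$ is $x_je_{\alpha(j)}$ for some number $x_j$. So
\[
(\tilde\St+\tilde\St^T)_{jk}=x_jx_k(\St+\St^T)_{\alpha(j)\alpha(k)}.
\]
Both symmetrized matrices have $2$ on the diagonal, so $x_j=\pm1$. Replacing $\tilde\psi_j$ by $x_j\tilde\psi_j$ gives the result.
\end{proof}

For $s=1$ this is a statement about hyperelliptic Hurwitz spaces; Stokes matrices of Hurwitz spaces were computed in~\cite{Sh}. For an example of a different kind, take the quantum cohomology of $\mathbb P^2$ at a point where all entries of $\St$ above the diagonal equal $3$. The one-phase Whitham equations with $g=(1,0,0)$ are then bi-Hamiltonian. They belong to the principal hierarchy of a five-dimensional Frobenius manifold of charge $2$, with spectrum $\{-1,-\frac12,0,\frac12,1\}$ and Stokes matrix
\[
\begin{pmatrix}
1&2&2&3&3\\
0&1&2&3&3\\
0&0&1&3&3\\
0&0&0&1&3\\
0&0&0&0&1
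\end{pmatrix}.
\]

\end{document}
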